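\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\biboptions{sort&compress}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\journal{...}

\begin{document}

\title{H\"older embeddings of finite-dimensional compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal H\"older exponent in the Menger--N\"obeling embedding theorem. Let $n\ge1$. If $k\ge 2n+2$ and $0<\alpha<1-\frac{n}{k-2}$, then every compact metric space of topological dimension $n$ admits an injective $\alpha$-H\"older map into $\R^k$. Nothing is assumed about the metric. Both bounds are sharp: a single $n$-dimensional compact subset of the Hilbert cube has no H\"older injection into $\R^{2n+1}$ and, for $k\ge2n+2$, no $\alpha$-H\"older injection into $\R^k$ with $\alpha>1-\frac{n}{k-2}$.

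We also show that the critical exponent is $1-\frac{n+1}{k}$ for injectivity of a typical map and $1-\frac nk$ for existence of a light map. Finally, strengthening a result of Lipin, we prove that every uncountable metric space carries a real Lipschitz function with uncountable range.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the following

\begin{question}
\label{IQ1}
Fix $n\ge1$. For which $k$ and $\alpha\in(0,1]$ does every compact metric space of topological dimension $n$ admit an injective $\alpha$-H\"older map into $\R^k$?
\end{question}

The question is prompted by a paper of A.E.~Lipin \cite{lipin}. To prove that every uncountable subset of a metrizable space has an uncountable image under some continuous real function on the space, he constructs maps into $\R^2$ which are injective on certain zero-dimensional sets, and shows that $\R$ would not suffice. For compact sets of dimension $n$, injective maps into $\R^{2n+1}$ are given by the Menger--N\"obeling theorem \cite[Chapter V]{hw}. Neither result controls the modulus of continuity.

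The quantitative embedding theorems known to us assume that some \emph{metric} dimension is finite. Assouad \cite{assouad} treats doubling spaces, and Foias and Olson \cite{foias} treat sets of finite box dimension. Closest to Question \ref{IQ1} is Le Donne's Lipschitz version of the Menger--N\"obeling theorem for compacta of finite packing dimension \cite{ledonne}. Colvin \cite{colvin} and Kovalev \cite{kovalev} study how far bi-H\"older maps can lower the Hausdorff dimension. All these dimensions may be infinite even for an arc. Then the inverse of an embedding cannot be H\"older, and we require nothing of it.

We answer Question \ref{IQ1} for all exponents except the critical one. The answer is positive if
$$k\ge 2n+2\quad\text{and}\quad \alpha<1-\frac{n}{k-2}$$
(Theorem \ref{AT2}). It is negative if $k\le 2n+1$, and also if $k\ge2n+2$ and $\alpha>1-\frac n{k-2}$ (Theorem \ref{CT1}). Thus the classical dimension $2n+1$ allows no H\"older exponent, one more coordinate allows every exponent below $1/2$, and no number of coordinates allows a Lipschitz map.

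The method gives H\"older forms of three other classical theorems.
\begin{itemize}
\item A typical continuous map of an $n$-dimensional compactum into $\R^{2n+1}$ is injective. For H\"older maps into $\R^k$, $k\ge2n+2$, the critical exponent is $1-\frac{n+1}{k}$ (Theorem \ref{AT1}). So for $k>2n+2$ there is a range of exponents in which embeddings always exist but need not be dense.
\item By a theorem of Hurewicz, such a compactum has a light map into $\R^n$. For light H\"older maps into $\R^k$ the critical exponent is $1-\frac nk$ (Theorem \ref{AT3}).
\item By a theorem of Szpilrajn, it has a homeomorphic image of Hausdorff dimension $n$. An injective $\alpha$-H\"older map can always bring the Hausdorff dimension down to at most $\lfloor \frac n{1-\alpha}\rfloor+1$ (Theorem \ref{AT2}), and in general not below $\lceil \frac n{1-\alpha}\rceil$.
\end{itemize}
The negative halves of these three statements form Theorem \ref{CT2}.

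The maps are constructed in Section \ref{A}. In the short Section \ref{B} we return to uncountable sets and prove Lipin's result for Lipschitz functions. Section \ref{C} contains the counterexample.

\section{Preliminaries}

The notation below is used throughout.

\begin{itemize}
\item A {\it compactum} is a compact metric space, and $\dim$ is the covering dimension. For an integer $p\le0$ the inequality $\dim Z<p$ means that $Z=\emptyset$. A map is {\it light} if its fibers contain no nondegenerate continua.

\item $I=[0,1]$, the space $\R^k$ carries the maximum norm, and $\lambda$ is Lebesgue measure. Cubes and boxes are closed and parallel to the axes. The coordinates of a map $f$ into $\R^k$ are $f_1,\dots,f_k$.

\item $\|f\|$ is the uniform norm, $[f]_\alpha=\sup_{x\ne y}|f(x)-f(y)|/\dist(x,y)^\alpha$, and $\|f\|_\alpha=\|f\|+[f]_\alpha$. The map $f$ is {\it $\alpha$-H\"older} if $[f]_\alpha<\infty$.

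\item For a compactum $X$ and $\alpha<1$, the Banach space $\lip_\alpha(X,\R^k)$ is the closure of the set of Lipschitz maps in the norm $\|\cdot\|_\alpha$. The word {\it approximate} refers to this norm.

\item For an open $U\subseteq X$ we put $b_U(x)=\min\{1,\dist(x,X\setminus U)\}$, with $b_X=1$. This function is $1$-Lipschitz and is positive exactly on $U$.

\item A closed set $S\subseteq X$ is a {\it partition} between $A$ and $B$ if $X\setminus S$ is the union of two disjoint open sets containing $A$ and $B$ respectively.
\end{itemize}

We use the elementary inequalities
\begin{equation}
\label{0E1}
[f]_\alpha\le(2\|f\|)^{1-\alpha}[f]_1^\alpha,\qquad \|\chi f\|_\alpha\le\|\chi\|_\alpha\|f\|_\alpha .
\end{equation}
By McShane's theorem \cite{mcshane}, an $\alpha$-H\"older map into $\R^k$ extends from a subset to the whole metric space without increase of $\|f\|$ and $[f]_\alpha$. In particular, the maps we construct may be regarded, as in \cite{lipin}, as maps of an ambient space which are injective on a given subset.

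We also use the separation theorem \cite[Theorem 1.5.13]{engelking}: if $A,B$ are disjoint closed subsets of a compactum $X$, $Z\subseteq X$ and $\dim Z<p$, then there is a partition $S$ between $A$ and $B$ with $\dim(S\cap Z)<p-1$. For degree, transversality, isotopies and surfaces see \cite{hirsch}.

Let us put the separation theorem into Lipschitz form.

\begin{proposition}
\label{0P1}
Let $X$ be a compactum, $Z\subseteq X$ and $\dim Z<p$. Let $f:X\to\R^j$ be Lipschitz, $T\subseteq\R$ finite and $\eta>0$. Then there is a map $g:X\to\R^j$ such that
\begin{enumerate}
\item[(1)] $\|g-f\|\le\eta$ and $[g]_1\le2[f]_1+1$;
\item[(2)] $g_l(x)=f_l(x)$ whenever $\dist(f_l(x),T)\ge\eta$;
\item[(3)] $\dim(Z\cap g^{-1}[T^j])<p-j$.
\end{enumerate}
\end{proposition}
\begin{proof}
It is enough to consider $j=1$, since we can then replace $Z$ by $Z\cap g_1^{-1}[T]$ and pass to the next coordinate. Decrease $\eta$ so that the intervals $[t-\eta,t+\eta]$, $t\in T$, are disjoint. Let $\theta:\R\to\R$ be the continuous function which is the identity outside these intervals, equals $t$ on $[t-\eta/2,t+\eta/2]$, and is affine on the remaining pieces. It is nondecreasing and $2$-Lipschitz.

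For $t\in T$ take a partition $S_t$ between $\{f\le t-\eta/2\}$ and $\{f\ge t+\eta/2\}$ with $\dim(S_t\cap Z)<p-1$. Let $U_t^-$ and $U_t^+$ be the intersections of the two corresponding open sets with $\{|f-t|<\eta\}$. Put
$$g=\theta\circ f+\varepsilon\sum_{t\in T}\bigl(b_{U_t^+}-b_{U_t^-}\bigr).$$
For small $\varepsilon\in(0,\eta/2)$ conditions (1) and (2) hold. We have $g>t$ on $U_t^+$, $g<t$ on $U_t^-$, and $g\ne t$ on $\{|f-t|\ge\eta\}$. So $g^{-1}(t)\subseteq S_t$, which gives (3).
\end{proof}

By \eqref{0E1}, for every $\alpha<1$ the maps $g$ approximate $f$ as $\eta\to0$.

\section{Constructing H\"older maps into $\R^k$}
\label{A}

In this section $\alpha\in(0,1)$ is fixed and $X$ is a compactum. We work with maps whose images lie in finitely many planes parallel to the axes.

\begin{definition}
A map $f:X\to\R^k$ is {\it $r$-flat on} a set $Y\subseteq X$ if there is a finite set $T\subseteq\mathbb{Q}$, called a {\it witness}, such that for every $x\in Y$ at least $k-r$ coordinates of $f(x)$ belong to $T$. If $Y=X$, we say that $f$ is {\it $r$-flat}.
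\end{definition}

Every map into $\R^k$ is $k$-flat. To lower $r$ by one, we first move the image off a plane of codimension $c$, and then spread a thin neighborhood of this plane over a whole cube. The width of the neighborhood is beyond our control, so the estimate must not depend on it. The self-similar construction below is of the kind used to concentrate a Jacobian on a Cantor set; compare \cite{muller}.

\begin{lemma}
\label{AL1}
Let $1\le c<r$, $\alpha<1-c/r$ and $F=\{1/2\}^c\times I^{r-c}$. There is a constant $C$ such that for every $w>0$ some Lipschitz map $G:I^r\to I^r$ has the following properties:
\begin{enumerate}
\item[(1)] $G$ is the identity on $\partial I^r$ and $[G-\id]_\alpha\le C$;
\item[(2)] $G$ is $(r-1)$-flat on $\{y:\dist(y,F)\ge w\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a large integer $m$ and put $\rho=m^{-1/\alpha}<1/m$. Divide $I^r$ into $m^r$ cubes $Q_s$ of side $1/m$ with centers $z_s$. Since $(r-c)/\alpha>r$, we may assume that $\lfloor 1/(2\rho)\rfloor^{r-c}\ge m^r$. Hence the interior of $I^r$ contains $m^r$ pairwise disjoint cubes $P_s$ of side $\rho$ with centers on $F$. Let $\varphi_s:I^r\to P_s$ and $\psi_s:I^r\to Q_s$ be the surjective homotheties with positive ratios.

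As $r\ge2$, the cubes $P_s$ can be shrunk about their centers, carried to the points $z_s$ and enlarged to their former size, while staying pairwise disjoint, parallel to the axes and inside $\Int I^r$. Extending this isotopy, we get a diffeomorphism $\Phi$ of $I^r$ which is the identity near the boundary and translates each $P_s$ onto the cube of side $\rho$ centered at $z_s$. Define $R:I^r\to I^r$ by
$$R(y)=z_s+\frac{y-z_s}{m\max\{2|y-z_s|,\rho\}},\qquad y\in Q_s.$$
The map $R$ is Lipschitz and is the identity on every $\partial Q_s$. So $G_1=R\circ\Phi$ is Lipschitz, is the identity on $\partial I^r$, equals $\psi_s\circ\varphi_s^{-1}$ on $P_s$, and sends all other points into $\bigcup_s\partial Q_s$.

Put $G_0=\id$. Let $G_{j+1}=\psi_s\circ G_j\circ\varphi_s^{-1}$ on $P_s$ and $G_{j+1}=G_1$ outside $\bigcup_s P_s$. These maps are continuous and are the identity on $\partial I^r$. By induction, some coordinate of $G_j(y)$ lies in $m^{-j}\Z$ unless $y$ belongs to one of the cubes $\varphi_{s_1}\circ\dots\circ\varphi_{s_j}[I^r]$. These cubes have side $\rho^j$ and centers on $F$, so $G_j$ satisfies (2) as soon as $\rho^j<w$.

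Denote $D_j=G_{j+1}-G_j$. For $j\ge1$ we have $D_j=m^{-1}D_{j-1}\circ\varphi_s^{-1}$ on $P_s$ and $D_j=0$ elsewhere. Since $m^{-1}=\rho^\alpha$, it follows that $\|D_j\|\le\rho^{\alpha j}$ and $[D_j]_1\le[D_0]_1\rho^{(\alpha-1)j}$. Thus, for $t=|y-y'|>0$,
$$\sum_{j}|D_j(y)-D_j(y')|\le\sum_{\rho^j\ge t}[D_0]_1\rho^{(\alpha-1)j}\,t+\sum_{\rho^j<t}2\rho^{\alpha j}\le Ct^\alpha .$$
So every $G_j$ is Lipschitz and satisfies (1) with the same $C$.
\end{proof}

\begin{lemma}
\label{AL2}
Let $1\le c<r\le k$ and $\alpha<1-c/r$. Let $Z\subseteq X$ be closed and $\dim Z<c$. Then every Lipschitz $r$-flat map $f:X\to\R^k$ can be approximated by Lipschitz $r$-flat maps which are $(r-1)$-flat on a neighborhood of $Z$.
\end{lemma}
\begin{proof}
Take a small rational $\delta\in(0,1)$ such that $\delta\Z$ contains a witness for $f$. Let $W$ be the set of points of $\R^k$ with at least $k-r$ coordinates in $\delta\Z$. It contains $f[X]$ and is the union of the $r$-dimensional faces of the grid of side $\delta$. Let $F^*$ be the closed set of points with at least $c$ coordinates in $\delta(\Z+\frac12)$, and let $T^*=\{t\in\delta(\Z+\frac12):|t|\le\|f\|+1\}$.

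For each $c$-element set of coordinates in turn, apply Proposition \ref{0P1} to these coordinates of the current map, with the set $T^*$ and a small $\eta<\delta/2$. After this step no point of $Z$ has all these $c$ coordinates of its image in $T^*$. Since $Z$ is compact, this survives the later steps if their values of $\eta$ are small enough. Coordinates with values in $\delta\Z$ are never changed. We obtain a map $u:X\to W$ such that
$$\|u-f\|\le\delta,\qquad [u]_1\le L,\qquad u[Z]\cap F^*=\emptyset,$$
where $L$ depends only on $[f]_1$ and $k$. Choose $w>0$ and a neighborhood $O$ of $Z$ with $\dist(u[O],F^*)\ge\delta w$.

Take $G$ from Lemma \ref{AL1} for this $w$. Let $\widetilde G:W\to W$ act on every $r$-face as the copy of $G$ scaled by $\delta$, and put $g=\widetilde G\circ u$. The copy of $F$ in each face lies in $F^*$, and $u[X]$ meets only finitely many faces. Hence $g$ is $r$-flat, and it is $(r-1)$-flat on $O$.

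The map $D=\widetilde G-\id$ vanishes on the boundaries of the $r$-faces, $\|D\|\le\delta$, and $[D]_\alpha\le C\delta^{1-\alpha}$ on each face. If $y$ is an interior point of an $r$-face and $y'\in W$ is outside this face, then the distance from $y$ to the boundary of the face is at most $|y-y'|$. It follows that $[D]_\alpha\le2C\delta^{1-\alpha}$ on the whole of $W$, and likewise that $D$ is Lipschitz. So $g=u+D\circ u$ is Lipschitz and
$$\|g-f\|_\alpha\le\|u-f\|_\alpha+\delta+2C\delta^{1-\alpha}L^\alpha .$$
By \eqref{0E1} the right side tends to $0$ with $\delta$.
\end{proof}

Next we make the images of two disjoint sets disjoint. This is done by induction on the dimension of the target.

\begin{definition}
A triple of integers $(p,q,d)$, $d\ge0$, is {\it separating} if for every compactum $X$ and all disjoint closed $A,B\subseteq X$ with $\dim A<p$ and $\dim B<q$, every Lipschitz map $X\to\R^d$ can be approximated by Lipschitz maps $g$ with $g[A]\cap g[B]=\emptyset$.
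\end{definition}

This notion is symmetric in $p$ and $q$. If $\min\{p,q\}\le0$, then the triple is trivially separating. Note also that $g[A]\cap g[B]=\emptyset$ is an open condition on $g$.

\begin{lemma}
\label{AL3}
Let $A,B\subseteq X$ be disjoint closed sets, $\dim A<p$, $\dim B<q$, and let $f:X\to\R^d$ be Lipschitz. Let $F_1,\dots,F_d\subseteq X$ be closed and denote $J(x)=\{l:x\in F_l\}$. Assume that
\begin{enumerate}
\item[(a)] there are disjoint finite sets $T,T'\subseteq\R$ with $f_l[A\cap F_l]\subseteq T$ and $f_l[B\cap F_l]\subseteq T'$ for all $l$;
\item[(b)] whenever $a\in A$, $b\in B$ and $J(a)\cap J(b)=\emptyset$, the triple
$$\bigl(p-|J(b)|,\ q-|J(a)|,\ d-|J(a)|-|J(b)|\bigr)$$
is separating.
\end{enumerate}
Then $f$ can be approximated by Lipschitz maps $g$ such that $g[A]\cap g[B]=\emptyset$ and $g_l=f_l$ on $F_l$ for all $l$.
\end{lemma}
\begin{proof}
Let $\mathcal L$ be the set of Lipschitz maps $g$ with $g_l=f_l$ on $F_l$ for all $l$, and let $\overline{\mathcal L}$ be its closure in $\lip_\alpha(X,\R^d)$. The level sets of $J(\cdot)$ are $\sigma$-compact. So $A\times B$ is a countable union of products $A'\times B'$ of nonempty compact sets on which $J(\cdot)$ takes constant values $J_A$ and $J_B$.

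It suffices to prove, for each such product, that any $g\in\mathcal L$ can be approximated by maps $g'\in\mathcal L$ with $g'[A']\cap g'[B']=\emptyset$. Indeed, by the Baire theorem the set $\{g\in\overline{\mathcal L}:g[A]\cap g[B]=\emptyset\}$ is then dense in $\overline{\mathcal L}$. Being open, it contains elements of $\mathcal L$ arbitrarily close to $f$.

If $J_A\cap J_B\ne\emptyset$, then $g'=g$ works by (a). Otherwise, let $J_0$ be the set of the remaining indices. We approximate $g$ by a Lipschitz map $h$, treating the three groups of coordinates separately. By Proposition \ref{0P1}, choose $h_l$ for $l\in J_B$ and for $l\in J_A$ so that the closed sets
\begin{align*}
A''&=\{a\in A':h_l(a)\in T'\text{ for all }l\in J_B\},\\
B''&=\{b\in B':h_l(b)\in T\text{ for all }l\in J_A\}
\end{align*}
satisfy $\dim A''<p-|J_B|$ and $\dim B''<q-|J_A|$. By (b), choose $h_l$ for $l\in J_0$ so that $A''$ and $B''$ have disjoint images under $(h_l)_{l\in J_0}$.

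The set $(A'\cup B')\setminus F_l$ is one of $A'$, $B'$, $A'\cup B'$, so it is compact. Fix a Lipschitz function $\chi_l$ equal to $1$ on this set and to $0$ on $F_l$, and put $g'_l=g_l+\chi_l(h_l-g_l)$. Then $g'\in\mathcal L$, and $g'\to g$ as $h\to g$ by \eqref{0E1}.

Suppose that $g'(a)=g'(b)$, where $a\in A'$ and $b\in B'$. For $l\in J_B$ we have $h_l(a)=g'_l(a)=g'_l(b)=f_l(b)\in T'$, so $a\in A''$. In the same way $b\in B''$. But $h_l(a)=h_l(b)$ for all $l\in J_0$, contrary to the choice of $h$.
\end{proof}

\begin{proposition}
\label{AP1}
Let $\mu\ge1$ and $e\ge0$ be integers and $\alpha<1-\frac{\mu}{2\mu+e}$. Then every triple $(p,q,d)$ with $d=p+q+e\ge0$ and $\min\{p,q\}\le\mu$ is separating.
\end{proposition}
\begin{proof}
We use induction on $d$. We may assume that $1\le p\le q$, so
$$\frac pd\le\frac p{2p+e}\le\frac\mu{2\mu+e}<1-\alpha .$$
Let $A$, $B$ and a Lipschitz map $f:X\to\R^d$ be given. By Lemma \ref{AL2} with $r=k=d$, $c=p$ and $Z=A$, we may assume that $f$ is $(d-1)$-flat on $A$ with a witness $T$. Apply Lemma \ref{AL3} with $F_l=A\cap f_l^{-1}[T]$ and $T'=\emptyset$. The triples in (b) have the form $(p,q-i,d-i)$ with $1\le i\le d$, and they are separating by the induction hypothesis.
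\end{proof}

Fix countably many pairs $(A,B)$ of disjoint closed subsets of $X$ such that the products $A\times B$ cover the complement of the diagonal in $X^2$. We call them {\it basic pairs}.

\begin{theorem}
\label{AT1}
Let $X$ be a compactum, $\dim X\le n$, $k\ge2n+2$ and $0<\alpha<1-\frac{n+1}k$. Then the injective maps form a dense $G_\delta$-subset of $\lip_\alpha(X,\R^k)$.
\end{theorem}
\begin{proof}
By Proposition \ref{AP1} with $\mu=n+1$ and $e=k-2n-2$, the triple $(n+1,n+1,k)$ is separating. So for each basic pair the set $\{g:g[A]\cap g[B]=\emptyset\}$ is open and dense. The intersection of these sets consists exactly of the injective maps.
\end{proof}

To reach a larger exponent we apply the Baire theorem in a smaller space, where the maps are flat from the start.

\begin{theorem}
\label{AT2}
Let $n\ge1$, $k\ge2n+2$ and $0<\alpha<1-\frac n{k-2}$. Then every compactum $X$ with $\dim X\le n$ admits an injective $\alpha$-H\"older map $g:X\to\R^k$. Moreover, $g[X]$ can be made to have Hausdorff dimension at most $\lfloor\frac n{1-\alpha}\rfloor+1$.
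\end{theorem}
\begin{proof}
Put $r=\lfloor\frac n{1-\alpha}\rfloor+1$. Then $n<r\le k-2$ and $\alpha<1-n/r$. Let $\mathcal S$ be the closure in $\lip_\alpha(X,\R^k)$ of the set of Lipschitz $r$-flat maps. It is complete and contains the zero map. Let us show that for each basic pair the open set $\{g\in\mathcal S:g[A]\cap g[B]=\emptyset\}$ is dense in $\mathcal S$.

Let $f$ be Lipschitz and $r$-flat. Take a partition $Z$ between $A$ and $B$ with $\dim Z<n$, and let $U$ be the side of $Z$ containing $B$. By Lemma \ref{AL2} with $c=n$, we may assume that $f$ is $(r-1)$-flat on an open set $O\supseteq Z$. Let $T$ be a common witness for both flatness properties of $f$.

The set $B\cup(U\setminus O)$ is a compact subset of $U$, so $b_U\ge k\varepsilon$ on it for some $\varepsilon>0$. For $l=1,\dots,k$ define
\begin{gather*}
\chi_l=\min\{1,\max\{0,\,b_U/\varepsilon-l+1\}\},\\
F_l=\{x:f_l(x)\in T\text{ and }\chi_l(x)\in\{0,1\}\}.
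\end{gather*}
All the functions $\chi_l$ equal $0$ on $A$ and $1$ on $B$. At a point of $O$ at most one of them has a value in $(0,1)$, and outside $O$ none does. Hence every point of $X$ lies in at least $k-r$ of the closed sets $F_l$.

Take a small rational $\tau>0$ such that $T'=T+\tau$ is disjoint from $T$, and put $f'=f+\tau(\chi_1,\dots,\chi_k)$. We apply Lemma \ref{AL3} to $f'$ with $p=q=n+1$ and $d=k$. Condition (a) is clear. Since all the sets $J(x)$ are nonempty, condition (b) follows from Proposition \ref{AP1} with $\mu=n$ and $e=k-2n-2$; here $2\mu+e=k-2$. We obtain a Lipschitz map $g$, as close to $f$ as we wish, such that $g[A]\cap g[B]=\emptyset$ and $g_l[F_l]\subseteq T\cup T'$ for all $l$. The last property shows that $g$ is $r$-flat, which proves the density.

Further, for $j\ge1$ consider the maps $g\in\mathcal S$ for which $g[X]$ has a finite open cover $\mathcal V$ with $\sum_{V\in\mathcal V}(\operatorname{diam}V)^{r+1/j}<1/j$. They form an open set which contains all Lipschitz $r$-flat maps and is therefore dense. By the Baire theorem some $g$ belongs to all the dense open sets we have described. This map is injective, and its image has Hausdorff dimension at most $r$.
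\end{proof}

Light maps require only Lemma \ref{AL2}.

\begin{theorem}
\label{AT3}
Let $X$ be a compactum, $n\ge1$, $\dim X\le n$ and $0<\alpha<1-\frac nk$. Then the light maps form a residual subset of $\lip_\alpha(X,\R^k)$.
\end{theorem}
\begin{proof}
For a basic pair choose pairwise disjoint partitions $Z_0,\dots,Z_k$ between $A$ and $B$, each of dimension less than $n$. The condition $\bigcap_i g[Z_i]=\emptyset$ is open, and it implies that no continuum in a fiber of $g$ meets both $A$ and $B$. So it suffices to show that this condition is dense.

By Lemma \ref{AL2}, the Lipschitz maps $f$ which are $(k-1)$-flat on $\bigcup_iZ_i$ are dense. Let $T$ be a witness for such an $f$, and let $\chi$ be a Lipschitz function equal to $i$ on $Z_i$. For small $\tau>0$ the $k+1$ sets $T+i\tau$ are pairwise disjoint. Put $g=f+\tau(\chi,\dots,\chi)$. A common point of all $g[Z_i]$ would have a coordinate in each of these sets, which is impossible in $\R^k$.
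\end{proof}

\section{Lipschitz images of uncountable sets}
\label{B}

We shall see that Theorem \ref{AT2} has no Lipschitz version. In the setting of \cite{lipin}, on the other hand, the exponent $1$ can be reached. The proof adapts Lipin's trees of segments in the plane.

\begin{theorem}
\label{BT1}
For every uncountable subset $A$ of a metric space $X$ there is a Lipschitz function $f:X\to\R$ such that $f[A]$ is uncountable.
\end{theorem}
\begin{proof}
By McShane's theorem we may assume that $A=X$. Suppose that every Lipschitz function on $X$ has countable range. Then $X$ is separable, because any bounded function on an $\varepsilon$-separated set is Lipschitz. Considering the distances to points, we see that $X$ has a base of clopen sets.

Let $P\subseteq X$ be clopen. Enumerate the positive values of $b_P$ as $t_1,t_2,\dots$, and let $O$ be the union of the open intervals with centers $t_i$ and radii $2^{-i-3}t_i$. The function $\theta(t)=\lambda([0,t]\setminus O)$ is $1$-Lipschitz, and $t/2\le\theta(t)\le t$. So $h_P=\theta\circ b_P:X\to I$ is $1$-Lipschitz, is positive exactly on $P$, and is locally constant on $P$.

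Put $\mathcal P_0=\{X\}$. To obtain $\mathcal P_{i+1}$, split each $P\in\mathcal P_i$ into countably many nonempty clopen sets of diameter less than $2^{-i}$ on which $h_P$ is constant; call them the sons of $P$. To each $P\in\mathcal P_i$ we assign a closed triangle $\Delta_P\subseteq\R^2$, its vertex $z_P$ and a vector $v_P$, starting with $z_X=0$, so that
\begin{enumerate}
\item[(1)] $|v_P|\le2^{-i}$ and $z_P+tv_P\in\Int\Delta_P$ for $0<t\le1$;
\item[(2)] if $Q$ is a son of $P$ and $h_P=t$ on $Q$, then $z_Q=z_P+tv_P$ and $\Delta_Q\subseteq\Int\Delta_P$;
\item[(3)] the triangles of distinct sons of $P$ have disjoint interiors.
\end{enumerate}
The triangles of the sons of $P$ are chosen one at a time, each meeting the line $z_P+\R v_P$ only at the vertex $z_Q$. Finitely many such triangles leave a small free sector at every point of this line, so the choice is always possible.

Define $F=\sum_i\sum_{P\in\mathcal P_i}h_Pv_P$. The $i$-th inner sum is $2^{1-i}$-Lipschitz and bounded by $2^{-i}$, so $F$ is Lipschitz. If $x\in P_i\in\mathcal P_i$ for all $i$, then $F(x)=\lim_i z_{P_i}$, and hence $F(x)\in\Delta_{P_{i+1}}\subseteq\Int\Delta_{P_i}$ for all $i$. By (3), $F$ is injective. Both coordinates of $F$ have countable range, so $X$ is countable, a contradiction.
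\end{proof}

\section{Why $k-2$, or a compactum with very thin holes}
\label{C}

Now $n\ge1$ and $0<\alpha\le1$. We give the Hilbert cube $I^\N$ the metric $\bigl(\sum_i4^{-i}(x_i-y_i)^2\bigr)^{1/2}$ and identify $I^N$ with the set of sequences vanishing after the $N$-th place.

Let $\Lambda=\{0,1,\frac12,\frac13,\dots\}$, and let $D=\{t_1,t_2,\dots\}$ be a dense subset of $I\setminus\Lambda$. Choose $w_j\in(0,8^{-j}]$ so small that $V_j=\bigcup_{i\le j}[t_i-w_j,t_i+w_j]$ is disjoint from $\Lambda$. Define
\begin{gather*}
H_j=\{x\in I^\N:\text{at least }n+1\text{ of the numbers }x_1,\dots,x_j\text{ lie in }V_j\},\\
M_n=I^\N\setminus\bigcup_{j}\Int H_j .
\end{gather*}
The sets $H_j$ and $M_n$ are compact, and $I^n$ misses every $H_j$. A point of $M_n$ has at most $n$ coordinates in $D$. For each finite $m$, the set of points with exactly $m$ coordinates in $D$ is a countable union of relatively closed copies of $(I\setminus D)^\N$, so it is zero-dimensional. Therefore $\dim M_n=n$.

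Every H\"older map from $M_n$ to a Euclidean space is tacitly extended to $I^\N$ by McShane's theorem. The idea is that many of its fibers avoid all the holes $H_j$ and are too large to fit into the remaining coordinates.

\begin{lemma}
\label{CL1}
Let $r\ge1$, $m\ge0$, $N\ge r+m$ and $r(1-\alpha)<n+1-m$. There is a convergent series $\sum_j\varepsilon_j$ such that
$$\lambda(\varphi[P\cap H_j])\le\varepsilon_j[\varphi]_\alpha^r$$
for every $\alpha$-H\"older map $\varphi:I^\N\to\R^r$, every $j$, and every set $P\subseteq I^N$ obtained by fixing all but $r+m$ coordinates at values from $\Lambda$.
\end{lemma}
\begin{proof}
A point of $P\cap H_j$ has $n+1$ of its free coordinates in $V_j$. So $P\cap H_j$ is empty if $r+m\le n$, and otherwise it is covered by $O(j^{n+1}w_j^{n+1-r-m})$ sets of diameter $O(w_j)$, with constants depending only on $N$. Thus we can take $\varepsilon_j=O(j^{n+1}w_j^\beta)$, where $\beta=n+1-m-r(1-\alpha)>0$.
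\end{proof}

\begin{definition}
A {\it frame of rank $r$} is a triple $(\varphi,U,E)$, where $\varphi:I^\N\to\R^r$ is $\alpha$-H\"older, $U\subseteq I^r$ is an $r$-dimensional box, $E\subseteq\R^r$ is a measurable set of positive measure, and for every $y\in E$:
\begin{enumerate}
\item[(a)] $y\notin\varphi[\partial U]$ and the degree $\deg(\varphi,U,y)$ is odd;
\item[(b)] $y\notin\varphi[U\cap H_j]$ for all $j$.
\end{enumerate}
\end{definition}

These conditions imply that $E\subseteq\varphi[M_n]$; in particular, $E$ is bounded.

\begin{lemma}
\label{CL2}
Let $(\varphi,U,E)$ be a frame of rank $r$, let $K$ be a union of $m$-dimensional faces of a cube $I^s$, and let $r(1-\alpha)<n+1-m$. For an integer $l\ge1$ put
$$E_l=E\setminus\Bigl(\varphi[\partial U\times l^{-1}I^s]\cup\bigcup_j\varphi[(U\times l^{-1}K)\cap H_j]\Bigr).$$
Then $\lambda(E\setminus E_l)\to0$ as $l\to\infty$.
\end{lemma}
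\begin{proof}
Apply Lemma \ref{CL1} with $N=r+s$ to each face of $K$. It shows that for every $\varepsilon>0$ there is $j_0$ such that
$$\sum_{j>j_0}\lambda\bigl(\varphi[(U\times l^{-1}K)\cap H_j]\bigr)<\varepsilon\quad\text{for all }l.$$
As $l\to\infty$, the compact sets $\varphi[\partial U\times l^{-1}I^s]$ and $\varphi[(U\times l^{-1}I^s)\cap H_j]$, $j\le j_0$, decrease to $\varphi[\partial U]$ and $\varphi[U\cap H_j]$. These limits are disjoint from $E$. Hence $\limsup_l\lambda(E\setminus E_l)\le\varepsilon$.
\end{proof}

We call a family $\mathcal F$ of $\alpha$-H\"older functions $I^\N\to\R$ {\it rich} if for any disjoint compact sets $P,Q\subseteq M_n$ some member of $\mathcal F$ is negative on $P$ and positive on $Q$.

\begin{lemma}
\label{CL3}
If $\mathcal F$ is rich, $r\ge1$ and $(r-1)(1-\alpha)<n$, then there is a frame $(\varphi,U,E)$ of rank $r$ such that all coordinates of $\varphi$ belong to $\mathcal F$.
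\end{lemma}
\begin{proof}
The segment $I^1$ misses every $H_j$. So for $r=1$ we can take $U=I^1$, any $\varphi\in\mathcal F$ with $\varphi(0)<0<\varphi(1)$, and $E=(\varphi(0),\varphi(1))$.

Let us pass from a frame $(\varphi,U,E)$ of rank $r$ to a frame of rank $r+1$, assuming that $r(1-\alpha)<n$. By Lemma \ref{CL2} with $K=I$ and $m=s=1$, some $E_l$ has positive measure. Choose $y\in E_l$ every neighborhood of which meets $E_l$ in a set of positive measure, and put $U'=U\times[0,1/l]$. The set $U'\cap\varphi^{-1}(y)$ lies in $M_n$ and misses $\partial U\times[0,1/l]$. Take $\psi\in\mathcal F$ which is negative on the part of this set in $U\times\{0\}$ and positive on its part in $U\times\{1/l\}$. Put $\varphi'=(\varphi,\psi)$.

Write the points of $U'$ as $(u,t)$. First deform $\psi$ linearly to the function $t-\frac1{2l}$. Then deform $\varphi(u,t)$ to $\varphi(u,0)$ through the maps $\varphi(u,\tau t)$, $\tau\in I$. During these homotopies the value $(y,0)$ is never taken on $\partial U'$. Hence
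$$\deg(\varphi',U',(y,0))=\deg(\varphi,U,y),$$
which is odd. So condition (a) for $\varphi'$ and $U'$ holds on a neighborhood $O$ of $(y,0)$. Condition (b) holds on $E_l\times\R$. Thus $(\varphi',U',O\cap(E_l\times\R))$ is a frame.
\end{proof}

We also need the van Kampen--Flores theorem in a form suitable for level sets. Let $K_m$ be the set of points of $I^{2m+3}$ which have at most $m+1$ nonzero coordinates, at least one of them equal to $1$. It is a union of $m$-dimensional faces of the cube. The device of adding the distance to $K_m$ as a coordinate is taken from \cite{bfz}.

\begin{lemma}
\label{CL4}
Let $U\subseteq\R^r$ be an $r$-dimensional box, and let $\varphi:U\times I^{2m+3}\to\R^r$ be continuous. Suppose that $y\notin\varphi[\partial U\times I^{2m+3}]$ and that $\deg(\varphi(\cdot,0),U,y)$ is odd. Then $Y=(U\times K_m)\cap\varphi^{-1}(y)$ does not embed in $\R^{2m}$.
\end{lemma}
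\begin{proof}
Assume that $y=0$. Take any continuous $h:Y\to\R^{2m}$, extend it to $U\times I^{2m+3}$, and put $\widetilde h(u,x)=(h(u,x),\dist(x,K_m))\in\R^{2m+1}$. Let $S$ be the Euclidean unit sphere of the hyperplane $\{z\in\R^{2m+3}:\sum_i z_i=0\}$; it has dimension $2m+1$. For $z\in S$ put $x(z)=z^+/\max_iz_i\in I^{2m+3}$, where $z^+$ is the positive part of $z$. Define a map on $U\times U\times S$ by
$$\Psi(u,v,z)=\Bigl(\varphi(u,x(z)),\ \varphi(v,x(-z)),\ \widetilde h(u,x(z))-\widetilde h(v,x(-z))\Bigr).$$

The map $\Psi$ is equivariant with respect to the free involution $(u,v,z)\mapsto(v,u,-z)$ and the linear involution $(a,b,c)\mapsto(b,a,-c)$. So it is a section of a vector bundle of rank $2r+2m+1$ over the quotient of $U\times U\times S$, a compact manifold with boundary of the same dimension. It has no zeros on the boundary. Hence its number of zeros modulo $2$, counted after a small transverse perturbation, is invariant under homotopies without zeros on the boundary.

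Take a smooth map $\varphi_0$ uniformly close to $\varphi(\cdot,0)$ and having $0$ as a regular value. It has an odd number $\nu$ of zeros. Let $L$ be a linear map of our hyperplane onto $\R^{2m+1}$. In the first two components of $\Psi$, contract $x(\pm z)$ to $0$ and then deform $\varphi(\cdot,0)$ linearly to $\varphi_0$. Deform the third component linearly to $Lz$. This homotopy is equivariant and has no zeros on the boundary. The resulting map $(\varphi_0(u),\varphi_0(v),Lz)$ has $2\nu^2$ transverse zeros, which give an odd number $\nu^2$ of zeros in the quotient. Therefore $\Psi(u,v,z)=0$ for some $u,v,z$.

The vectors $x(z)$ and $x(-z)$ have disjoint nonempty supports, so one of them lies in $K_m$. Their distances to $K_m$ are equal, so both do. Thus $(u,x(z))$ and $(v,x(-z))$ are distinct points of $Y$ with the same image under $h$.
\end{proof}

\begin{theorem}
\label{CT1}
If there is an injective $\alpha$-H\"older map $g:M_n\to\R^k$, then $k\ge2n+2$ and $\alpha\le1-\frac n{k-2}$.
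\end{theorem}
\begin{proof}
Suppose first that $k\le2n+1$. We may assume that $k=2n+1$ and that $g_1$ takes different values at the endpoints of $I^1$. If $E$ is the open interval between these values, then $(g_1,I^1,E)$ is a frame of rank $1$. Since $1-\alpha<1$, Lemma \ref{CL2} applies with $m=n$ and $K=K_n$. So there are $l$ and $y\in E_l$. The set $(I^1\times l^{-1}K_n)\cap g_1^{-1}(y)$ lies in $M_n$, and $g$ embeds it in $\{y\}\times\R^{2n}$. This contradicts Lemma \ref{CL4}.

Now suppose that $k\ge2n+2$ and $\alpha>1-\frac n{k-2}$. Put $r=k-2$, so that $r(1-\alpha)<n$. Since $g$ is injective on $M_n$, the functions $\theta\circ g$ with $\theta\in C^\infty(\R^k)$ form a rich family. By Lemma \ref{CL3} there is a frame $(\varphi,U,E)$ of rank $r$ with $\varphi=p\circ g$, where $p:\R^k\to\R^{k-2}$ is smooth.

Apply Lemma \ref{CL2} with $m=1$ and $K=K_1$. Almost every point of $E$ belongs to infinitely many of the sets $E_l$. By Sard's theorem we can choose such a point $y$ which is a regular value of $p$. For the infinitely many $l$ with $y\in E_l$, the sets
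$$Y_l=(U\times l^{-1}K_1)\cap\varphi^{-1}(y)$$
are pairwise disjoint compact subsets of $M_n$. By Lemma \ref{CL4} none of them embeds in the plane. Their homeomorphic images $g[Y_l]$ are pairwise disjoint and lie in the smooth orientable surface $\Sigma=p^{-1}(y)$.

Take a compact subsurface $\Sigma_0\subseteq\Sigma$ whose interior contains the compact set $\Sigma\cap g[M_n]$. Discard the finitely many sets $g[Y_l]$ which contain a component of $\Sigma_0$. Any $s$ of the remaining sets have pairwise disjoint neighborhoods in $\Sigma_0$ which are compact subsurfaces without closed components. These subsurfaces do not embed in the plane. So each of them has a component of positive genus, and hence contains two circles meeting transversally in a single point. The intersection matrix modulo $2$ of the resulting $2s$ circles is nonsingular. Therefore $\dim H_1(\Sigma_0;\Z_2)\ge2s$ for every $s$, which is impossible.
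\end{proof}

\begin{corollary}
There is a one-dimensional compact subset of Hilbert space which admits no injective Lipschitz map into any Euclidean space and no injective H\"older map into $\R^3$.
\end{corollary}

The same space shows that the other bounds of Section \ref{A} are sharp.

\begin{theorem}
\label{CT2}
Let $n,k\ge1$ and $0<\alpha\le1$.
\begin{enumerate}
\item[(1)] If $1-\frac{n+1}k<\alpha<1$, then the injective maps are not dense in $\lip_\alpha(M_n,\R^k)$.
\item[(2)] If $\alpha>1-\frac nk$, then there is no light $\alpha$-H\"older map $M_n\to\R^k$.
\item[(3)] The image of $M_n$ under an injective $\alpha$-H\"older map into any metric space has Hausdorff dimension at least $\lceil\frac n{1-\alpha}\rceil$. For $\alpha=1$ this dimension is infinite.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\pi$ be the projection onto the first $k$ coordinates, and suppose that injective maps $g^i$ converge to $\pi$ in $\lip_\alpha(M_n,\R^k)$. Extending the differences $g^i-\pi$, we may assume that $\|g^i-\pi\|_\alpha\to0$ on $I^\N$. Since $\sum_j\lambda(V_j)<1$, the set $E=\bigl((0,1)\setminus\bigcup_jV_j\bigr)^k$ has positive measure.

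Let $P$ be either of the disjoint faces $I^k\times\{0\}$ and $I^k\times\{1\}$ of $I^{k+1}$. By stability of the degree, every $y\in E$ lies in $g^i[P]$ for large $i$. For each fixed $j$ the compact set $\pi[P\cap H_j]$ misses $E$, so $y\notin g^i[P\cap H_j]$ for large $i$. By Lemma \ref{CL1} with $r=k$ and $m=0$, the series $\sum_j\lambda(g^i[P\cap H_j])$ converges uniformly in $i$. It follows that $\lambda(E\setminus g^i[P\cap M_n])\to0$. This holds for both faces, so $g^i$ is not injective on $M_n$ for large $i$.

(2) Suppose that $g$ is such a map. Let $\mathcal F$ consist of the $\alpha$-H\"older functions on $I^\N$ whose restrictions to $M_n$ locally have the form $\theta\circ g$ with $\theta\in C^\infty(\R^k)$. Let us check that $\mathcal F$ is rich.

Let $P,Q\subseteq M_n$ be disjoint and compact. For $y\in g[M_n]$ the fiber $M_n\cap g^{-1}(y)$ is zero-dimensional. So it splits into disjoint compact sets $P_y$ and $Q_y$ such that $P\cup P_y$ and $Q\cup Q_y$ are disjoint. Take a Lipschitz function $\sigma_y$ equal to $-1$ near $P\cup P_y$ and to $1$ near $Q\cup Q_y$. Take a smooth $\theta_y\ge0$ with $\theta_y(y)>0$ and with support so small that $\sigma_y$ is locally constant near $M_n\cap g^{-1}[\operatorname{supp}\theta_y]$. Choose finitely many $y$ such that $\sum_y\theta_y>0$ on $g[M_n]$. Then $\sum_y\sigma_y\cdot(\theta_y\circ g)$ belongs to $\mathcal F$, is negative on $P$ and is positive on $Q$.

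Since $k(1-\alpha)<n$, Lemma \ref{CL3} gives a frame $(\varphi,U,E)$ of rank $k+1$ with coordinates in $\mathcal F$. But $\varphi[M_n]$ is covered by finitely many smooth images of $\R^k$, so it is null in $\R^{k+1}$ and cannot contain $E$.

(3) Let $g$ be such a map. The $\alpha$-H\"older extensions of the functions $\theta\circ g$, where $\theta$ is Lipschitz on $g[M_n]$, form a rich family. By Lemma \ref{CL3}, the space $g[M_n]$ has a Lipschitz image of positive measure in $\R^r$ whenever $(r-1)(1-\alpha)<n$. So its Hausdorff dimension is at least every such $r$.
\end{proof}

Our arguments leave open the critical case of Question \ref{IQ1}.

\begin{question}
Let $n\ge1$ and $k\ge2n+2$. Does every $n$-dimensional compactum admit an injective map into $\R^k$ which is H\"older with exponent exactly $1-\frac n{k-2}$?
\end{question}

A version of Lemma \ref{AL1} for $\alpha=1-c/r$ would give, in the limit $w\to0$, a $\frac{r-c}{r}$-H\"older map of $I^{r-c}$ onto $I^r$. The existence of such maps, which goes back to a problem of Arnold, was established only recently \cite{badger}; see also \cite{shchepin}.

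\end{document}
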